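\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\BB}{\mathcal B}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sech}{sech}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Dispersive estimates for KdV]
{Dispersive estimates for the Korteweg--de Vries equation
with integrable data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Korteweg--de Vries equation on the line with real data
$u_0\in L^1$ of arbitrary size. If $-d^2/dx^2+u_0$ has no negative
eigenvalue, we prove that $\|u(t)\|_{L^\infty}$ is bounded, for all
$t\ne0$ and with an absolute constant, by the smaller of
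$|t|^{-1/3}\|u_0\|_{L^1}$ and $|t|^{-2/5}\|u_0\|_{L^1}^{4/5}$.
The second bound is optimal for large times, and the rate improves to
$|t|^{-1/2}$ when $(1+|x|)u_0\in L^1$. In the presence of eigenvalues
the same estimates hold after subtracting an explicit contribution of
the discrete spectrum. As an application we obtain soliton resolution
in the uniform norm for all integrable data.
\end{abstract}

\maketitle

\section{Introduction}\label{sec.intro}

Let $u(t,x)$ be the real valued solution of the Korteweg--de Vries
equation
\begin{equation}\label{eq.kdv}
  u_t+u_{xxx}=6uu_x,\qquad u(0,x)=u_0(x),\qquad x\in\R.
\end{equation}
By a theorem of Killip and Vi\c san \cite{KV}, the flow on the Schwartz
class extends uniquely to a jointly continuous map
$\R\times H^{-1}\to H^{-1}$. Since $L^1\subset H^{-1}$, this defines
$u$ for all integrable data. If the nonlinear term is dropped, the
boundedness of the Airy function gives the \emph{dispersive estimate}
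\begin{equation}\label{eq.airy}
  \|u(t)\|_{L^\infty}\le C|t|^{-1/3}\|u_0\|_{L^1}.
\end{equation}

For the nonlinear equation there is an obstruction to \eqref{eq.airy}.
The operators
\begin{equation*}
  H(t)=-d^2/dx^2+u(t,x)
\end{equation*}
have the same eigenvalues as $H=H(0)$, so that a negative eigenvalue
$-\kappa^2$ forces $\|u(t)\|_{L^\infty}\ge\kappa^2$ for all $t$. The
problem studied here is whether this is the only obstruction. Smallness
of the data does not help. Indeed, the scale invariant parameter is
$|t|\,\|u_0\|_{L^1}^3$, so an estimate for all times is the same thing
as an estimate at time one whose constant is independent of the size
of the data.

For smooth and rapidly decaying data much is known from inverse
scattering. The asymptotic regions were described by Ablowitz and Segur
\cite{AS}. The emergence of solitons on right half lines was proved by
Eckhaus and Schuur \cite{ES}, and the nonlinear steepest descent method
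was applied in \cite{DVZ} to the collisionless shock region and in
\cite{GT} to the soliton and similarity regions. These results require
moments and derivatives of $u_0$, and their constants depend on the
scattering data. The closest result to \eqref{eq.airy} is due to Ifrim,
Koch and Tataru \cite{IKT}. They proved linear decay under the assumption
\begin{equation*}
  \|u_0\|_{\dot B^{-1/2}_{2,\infty}}+\|xu_0\|_{\dot H^{1/2}}\le\epsilon
\end{equation*}
for $|t|\ll\epsilon^{-3}$, which is the time scale on which solitons may
appear. We also mention \cite{FKVZ}, where a global $L^1$--$L^\infty$
estimate is proved for the quintic Schr\"odinger equation on the line.
That argument rests on the spacetime bounds which give scattering, and
these have no counterpart for \eqref{eq.kdv}. As far as we know, no
global decay estimate in terms of $\|u_0\|_{L^1}$ was available for
\eqref{eq.kdv}.

To state our result we need some notation. We write $L^1_1$ for the
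space of functions $f$ with $(1+|x|)f\in L^1$. Let
$-\kappa_1^2<-\kappa_2^2<\dots$ be the negative eigenvalues of $H$; for
$u_0\in L^1$ there may be infinitely many. Let $-\nu_j(t,x)^2$ be the
negative eigenvalues, with multiplicity, of $H(t)$ with a Dirichlet
condition at the point $x$. We take $\kappa_j,\nu_j>0$ and complete
finite sequences with zeros. By the min-max principle
$\kappa_j\ge\nu_j\ge\kappa_{j+1}$. Hence the \emph{discrete part} of the
solution,
\begin{equation}\label{eq.ud}
  u_d(t,x)=-2\sum_j\bigl(\kappa_j^2-\nu_j(t,x)^2\bigr),
\end{equation}
satisfies $-2\kappa_1^2\le u_d\le0$. For a pure multisoliton $u_d=u$,
while $u_d=0$ if $H\ge0$.

Our main result is the following.

\begin{thm}\label{thm.1}
There is an absolute constant $C$ such that, for all real $u_0\in L^1$
and all $t\neq0$,
\begin{equation}\label{eq.main}
  \|u(t)-u_d(t)\|_{L^\infty}\le
  C\min\Bigl\{|t|^{-1/3}\|u_0\|_{L^1},\
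              |t|^{-2/5}\|u_0\|_{L^1}^{4/5}\Bigr\}.
\end{equation}
In particular, \eqref{eq.airy} holds for all $t\ne0$ if and only if
$H\ge0$. If moreover $u_0\in L^1_1$, then
\begin{equation}\label{eq.main2}
  \|u(t)-u_d(t)\|_{L^\infty}\le C\bigl(\|u_0\|_{L^1_1}\bigr)\,|t|^{-1/2}.
\end{equation}
\end{thm}

\begin{remark}\label{rem.fast}
For $|t|\,\|u_0\|_{L^1}^3\gg1$ the bound \eqref{eq.main} is better than
the linear one. Since $u_d\le0$, it applies to the positive part of
$u(t)$ without any spectral assumption. No condition at zero energy is
needed in \eqref{eq.main} or \eqref{eq.main2}. The proof of
\eqref{eq.main} also covers finite real measures $u_0$, with the total
variation in place of the $L^1$ norm.
\end{remark}

\begin{remark}\label{rem.DF}
The proof has a parallel in the linear theory of D'Ancona and
Fanelli \cite{DF}; see also Goldberg and Schlag \cite{GS}. In \cite{DF}
the wave operator is written as a spectral integral involving
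$f_+f_-/W$, where $f_\pm$ are the Jost functions and $W$ is their
Wronskian. The decisive step is to remove the exponential loss in the
classical estimates of $f_\pm$ on the half line where they are not
normalized. Here $u-u_d$ is a spectral integral of the argument of the
same quotient, normalized by its free value, and the obstacle is again
an exponential loss, of size $\exp(\|u_0\|_{L^1}/|k|)$ at frequency $k$.
For $L^1_1$ data the bound of \cite{DF} reduces this loss to a power
(Lemma \ref{lem.T}), and this is the source of the rate in
\eqref{eq.main2}. The main new step is Lemma \ref{lem.harm}. It removes
the loss altogether along those rays which start from a point where the
maximal function of $u_0$ is small.
\end{remark}

\begin{remark}\label{rem.credit}
The trace formula that we use is known, see \cite{GHS}, and the diagonal
Green's function is also the basic object in \cite{KV}. The use of
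subharmonicity of transfer matrix norms is familiar from the theory of
Lyapunov exponents \cite{CS}. The boundary inequality in Lemma
\ref{lem.harm} is reminiscent of the variational conditions of Lax and
Levermore \cite{LL}.
\end{remark}

\begin{remark}\label{rem.not}
We do not obtain an asymptotic profile for the radiation as in
\cite{DVZ}, \cite{GT}, nor the spatially weighted bounds of \cite{IKT}.
\end{remark}

The two large time rates in Theorem \ref{thm.1} cannot be improved.

\begin{prop}\label{prop.sharp}
There is $c>0$ such that, whenever $tM^3\ge1/c$ and $M>0$, some Schwartz
datum with $H\ge0$ and $\|u_0\|_{L^1}\le M$ satisfies
$\|u(t)\|_{L^\infty}\ge c\,t^{-2/5}M^{4/5}$. Moreover, every nonzero
Schwartz solution satisfies
$\inf_{|t|\ge1}|t|^{1/2}\|u(t)\|_{L^\infty}>0$.
\end{prop}

\begin{proof}
Let $U\ne0$ be a Schwartz solution. By the conservation laws its $L^2$
norm is constant and its $H^2$ norm is bounded. Hence
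\begin{equation*}
  \Bigl|\frac d{dt}\int x^2U^2dx\Bigr|
  =\Bigl|\int xU(6U_{xx}-8U^2)dx\Bigr|\le C_U\|xU\|_{L^2},
\end{equation*}
and for $|t|\ge1$ we get, with a new constant $C_U$,
\begin{equation*}
  \|U(t)\|_{L^1}\le C\|U\|_{L^2}^{1/2}\|xU\|_{L^2}^{1/2}\le C_U|t|^{1/2}.
\end{equation*}
The second claim follows from
$\|U\|_{L^2}^2\le\|U\|_{L^1}\|U\|_{L^\infty}$. For the first one, fix
$U$ with $U(0)\ge0$ and set
$u(s,x)=\theta^2U(\theta^3(s-t),\theta x)$, where
$C_U\theta^{5/2}t^{1/2}=M$. If $tM^3\ge C_U^3$ then $\theta^3t\ge1$, and
so $\|u_0\|_{L^1}\le M$. We have $H\ge0$ because $u(t)\ge0$, and
$\|u(t)\|_{L^\infty}=\theta^2\|U(0)\|_{L^\infty}$.
\end{proof}

As an application, we obtain the resolution into solitons, uniformly on
the whole line, for every integrable datum.

\begin{prop}\label{prop.sol}
Let $u_0\in L^1$ be real. For each $j$ with $\kappa_j>0$ there is a
function $x_j(t)=4\kappa_j^2t+O(1)$ such that, for every $J$ with
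$\kappa_J>0$,
\begin{equation}\label{eq.sol}
  \limsup_{t\to+\infty}\Bigl\|u(t)+\sum_{j=1}^J2\kappa_j^2
  \sech^2\bigl(\kappa_j(\,\cdot-x_j(t))\bigr)\Bigr\|_{L^\infty}
  \le2\kappa_{J+1}^2.
\end{equation}
\end{prop}

The right hand side vanishes if $H$ has exactly $J$ negative eigenvalues,
and it tends to zero as $J\to\infty$ if there are infinitely many.

Section \ref{sec.jost} contains the trace formula and the estimates of
the Jost functions. High energies are treated in Section \ref{sec.high}.
Low energies are treated in Section \ref{sec.low}, where the proof of
Theorem \ref{thm.1} is completed. Proposition \ref{prop.sol} is proved
in Section \ref{sec.disc}.

\section{Growth properties of the Jost functions}\label{sec.jost}

Unless otherwise stated, $u_0$ is from now on a real Schwartz function
and $M=\|u_0\|_{L^1}$. We write $k=\xi+i\eta$ and $\lambda=k^2$. The
letter $C$ denotes absolute constants. We denote by $B(s,R)$ a disc
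centered at $s\in\R$ and by $B^+(s,R)$ its upper half, by $P_z(s)$ the
Poisson kernel of the upper half plane and by $P[d]$ the Poisson
integral of $d$. The closed interval with endpoints $y,y'$ is written
$[y,y']$, whatever their order.

Equation \eqref{eq.kdv} is the compatibility condition of the system
\begin{equation}\label{eq.lax}
  -\psi_{xx}+u\psi=k^2\psi,\qquad \psi_t=(2u+4k^2)\psi_x-u_x\psi .
\end{equation}
Thus a solution of \eqref{eq.lax} exists and is unique for any values of
$\psi,\psi_x$ at one point of the $(t,x)$ plane. For fixed values it is
entire in $k^2$. For $\eta\ge0$ the \emph{Jost functions} are the
solutions of \eqref{eq.lax} of the form
\begin{equation*}
  f_\pm(t,x,k)=e^{\pm i(kx+4k^3t)}m_\pm(t,x,k),\qquad
  m_\pm\to1\quad\text{as }x\to\pm\infty .
\end{equation*}
We shall use the following classical facts (see \cite{DT}, \cite{GT}).
\begin{itemize}
\item The functions $m_\pm(t,x,\cdot)$ are holomorphic for $\eta>0$,
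smooth up to $\eta=0$, and tend to $1$ at infinity. Their zeros with
$\eta>0$ are simple, and taken together they are the points $i\nu_j$
with $\nu_j>0$. The only possible real zero is a simple one at $k=0$.
\item The Wronskian $f_+\partial_xf_--f_-\partial_xf_+=-2ik\,a(k)$ is
independent of $t,x$. The zeros of $a$ are the points $i\kappa_j$ with
$\kappa_j>0$. They are simple, and there are at most $1+\int|y||u_0|dy$
of them.
\item For real $k\ne0$ we have $f_-=a\overline{f_+}+bf_+$, where
$|a|^2=1+|b|^2$ and $b(k)$ decreases rapidly at infinity.
\end{itemize}
We also need the Lieb--Thirring bound
$\sum\kappa_j\le\frac12\int(u_0)_-$ of \cite{HLT} and the identity
$\int u_0=\frac2\pi\int_\R\log|a|\,dk-4\sum\kappa_j$ of \cite{ZF}.
They give
\begin{equation}\label{eq.LT}
  \sum_j\nu_j\le\sum_j\kappa_j\le\frac M2,\qquad
  \int_\R\log|a(k)|\,dk\le\frac\pi2M .
\end{equation}

Fix $(t,x)$. Let $G(\lambda)$ be the value at $(x,x)$ of the kernel of
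$(H(t)-\lambda)^{-1}$, and set
\begin{equation*}
  g=-2ikG=\frac{f_+f_-}{a}=\frac{m_+m_-}{a}.
\end{equation*}
We regard $g$ as a function either of $k$ in the first quadrant, or of
$\lambda$ in the upper half plane. Since $\im G>0$, we have
\begin{equation}\label{eq.argg}
  |\arg g-\arg k|\le\pi/2 .
\end{equation}
Let $\zeta(\lambda)=\arg g(\lambda+i0)$ for real $\lambda$. For
$\lambda>0$ we have $g=|f_+|^2+(b/a)f_+^2$, so that
\begin{equation}\label{eq.zeta}
  |\zeta(k^2)|\le\frac\pi2\Bigl|\frac{b(k)}{a(k)}\Bigr|\le\frac\pi2,
  \qquad k>0 .
\end{equation}
For $\lambda<0$, counting the sign changes of $m_+m_-/a$, we see that
$\zeta=\pi$ on the intervals $(-\kappa_j^2,-\nu_j^2)$ and $\zeta=0$
almost everywhere else. Thus $\log g$ has bounded imaginary part, with
integrable boundary values. Since
$g=1+u(t,x)/(2\lambda)+o(1/\lambda)$ as $\lambda\to-\infty$, we obtain
\begin{equation}\label{eq.exp}
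  \log g(\lambda)=\frac1\pi\int_\R
  \frac{\zeta(\lambda')}{\lambda'-\lambda}\,d\lambda'
\end{equation}
and the \emph{trace formula}
\begin{equation}\label{eq.trace}
  u(t,x)-u_d(t,x)=-\frac2\pi\int_0^\infty\zeta(\lambda)\,d\lambda .
\end{equation}
The bound $|b|\lesssim M/|k|$ is far from integrable in $\lambda$, so we
must exploit cancellation in \eqref{eq.trace}.

To a solution $\psi$ of \eqref{eq.lax} with $k\ne0$ we associate the
column vector
\begin{equation*}
  v(y)=\frac12\Bigl(\psi+\frac{\psi_x}{ik},\
       \psi-\frac{\psi_x}{ik}\Bigr)^{T}\Big|_{t=0,\ x=y},
\end{equation*}
which satisfies
\begin{equation}\label{eq.v}
  v'=\begin{pmatrix}ik&0\\0&-ik\end{pmatrix}v+
  \frac{u_0}{2ik}\begin{pmatrix}1&1\\-1&-1\end{pmatrix}v .
\end{equation}
The transfer matrix is defined by $v(y)=T(y,y')v(y')$. When $u_0=0$ it
equals $T_0(y,y')=\mathrm{diag}(e^{ik(y-y')},e^{-ik(y-y')})$.

\begin{lem}\label{lem.T}
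For all complex $k\ne0$ and all $y,y'\in\R$,
\begin{align}
  e^{-|\eta||y-y'|}\|T(y,y')-T_0(y,y')\|
  &\le\exp\Bigl(\frac1{|k|}\int_{[y,y']}|u_0|\Bigr)-1,\label{eq.T1}\\
  e^{-|\eta||y-y'|}\|T(y,y')-T_0(y,y')\|
  &\le\frac{C_1}{|k|},\label{eq.T2}
\end{align}
where $C_1$ depends only on $\|u_0\|_{L^1_1}$.
\end{lem}

\begin{proof}
Estimate \eqref{eq.T1} follows by iterating Duhamel's formula for
\eqref{eq.v}. To prove \eqref{eq.T2} we may assume $y<y'$, because $T$
and $T_0$ have determinant one. The solution with $v(y')=(1,0)^T$ is
$\psi(0,s)=e^{ik(s-y')}\widetilde m_+(k,s)$ for $s\le y'$, where
$\widetilde m_+$ is the modified Jost function of the potential
$u_0\mathbf 1_{(-\infty,y']}$. We have the representation
\begin{equation*}
  \widetilde m_+(k,s)=1+\int_0^{y'-s}L(\sigma,s)e^{2ik\sigma}d\sigma
\end{equation*}
(see \cite{DT}), and by \cite[Lemma 3.2]{DF}
\begin{equation*}
  \|L(\cdot,s)\|_{L^1}\le C\bigl(\|u_0\|_{L^1_1}\bigr)(1+|s|)
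  \quad\text{for all }s .
\end{equation*}
Hence $|\psi(0,s)|\le C(\|u_0\|_{L^1_1})(1+|s|)e^{|\eta|(y'-s)}$ for all
complex $k$. Replacing $k$ by $-k$ gives the same bound when
$v(y')=(0,1)^T$. The last term in \eqref{eq.v} equals
$\frac{u_0\psi}{2ik}(1,-1)^T$, so one application of Duhamel's formula
gives \eqref{eq.T2}.
\end{proof}

For real $k\ne0$, $\|T(y,y')\|\to|a|+|b|$ as $y\to-\infty$,
$y'\to+\infty$. Therefore
\begin{equation}\label{eq.ab}
  |a|+|b|\le\min\{e^{M/|k|},\,1+C_1/|k|\}.
\end{equation}

At time $t$ we have no control of $\|u(t)\|_{L^1}$, but we can still
estimate the quotient of the two Jost functions. By the properties listed
above, $m_\pm=\BB_\pm O_\pm$, where $\BB_\pm$ are finite Blaschke
products and $O_\pm$ are outer functions.

\begin{lem}\label{lem.quot}
For all $t,x$ and all $k\ne0$ with $\eta\ge0$,
\begin{equation}\label{eq.quot}
  \bigl|\log|O_+/O_-|\bigr|\le
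  \log2+\min\{CM/|k|,\ 1+\log(1+C_1/|k|)\}.
\end{equation}
\end{lem}

\begin{proof}
On the real axis $|a|-|b|\le|f_-/f_+|\le|a|+|b|$, and the product of the
two bounds is $1$. Hence the left side of \eqref{eq.quot} is at most
$\log2+P[\log|a|](k)$. For $|s|\ge|k|/2$ we have $\log|a(s)|\le2M/|k|$.
For $|s|\le|k|/2$ we use $P_k(s)\le C/|k|$ and \eqref{eq.LT}. This gives
the first bound. The second one follows from
$|a(s)|\le\sqrt2\,|1+iC_1/s|$, since $1+iC_1/k$ is an outer function.
\end{proof}

The following notion lets us treat \eqref{eq.main} and \eqref{eq.main2}
together. For $K>0$ let
\begin{equation*}
  \Sigma_K=\{k\colon K\le\xi\le6K,\ 0\le\eta\le\xi\}.
\end{equation*}
We call a nonincreasing function $\omega\ge0$ \emph{admissible} for $u_0$
if for every $K>0$ there is a positive measure $\mu_K$, with
$\mu_K(\R)\le\omega(K)$, such that for $k\in\Sigma_K$
\begin{align}
  \|T(y,y')-T_0(y,y')\|&\le e^{\eta|y-y'|}\bigl(e^{\mu_K[y,y']}-1\bigr)
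   &&\text{if }|y-y'|\ge1/K,\label{eq.adm1}\\
  \bigl|\log|m_+/m_-|\bigr|&\le1+\omega(K)
   &&\text{for all }t,x.\label{eq.adm2}
\end{align}
As in \eqref{eq.ab}, condition \eqref{eq.adm1} implies
$|a|+|b|\le e^{\omega(K)}$ for real $k\in\Sigma_K$. Since
$|b/a|=\tanh\log(|a|+|b|)$, \eqref{eq.zeta} then gives
\begin{equation}\label{eq.zeta2}
  |\zeta(k^2)|\le2\omega(K),\qquad K\le k\le6K .
\end{equation}

\begin{cor}\label{cor.adm}
The functions $\omega(K)=CM/K$ and $\omega(K)=C_2\log(1+1/K)$ are
admissible, for an absolute constant $C$ and a constant $C_2$ depending
only on $\|u_0\|_{L^1_1}$.
\end{cor}

\begin{proof}
For $k\in\Sigma_K$ and $\nu>0$ we have
\begin{equation*}
  0\le\log\frac{|k+i\nu|}{|k-i\nu|}\le\frac{2\min\{\nu,\eta\}}\xi
  \le2\min\{\nu/K,1\}.
\end{equation*}
So in both cases \eqref{eq.adm2} follows from Lemma \ref{lem.quot},
\eqref{eq.LT} and the bound on the number of eigenvalues.

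For the first function, and for the second one when $K\ge1$, we obtain
\eqref{eq.adm1} from \eqref{eq.T1} with $d\mu_K=K^{-1}|u_0|dy$. In the
remaining case let $I=[-\frac1{2K},\frac1{2K}]$ and
\begin{equation*}
  d\mu_K=K^{-1}|u_0|\mathbf 1_{\R\setminus I}\,dy
  +\log(1+C_1/K)\bigl(\delta_{-1/(2K)}+\delta_{1/(2K)}\bigr).
\end{equation*}
The total mass is at most $2\|u_0\|_{L^1_1}+2\log(1+C_1/K)$. A closed
interval of length at least $1/K$ which meets $I$ contains an endpoint
of $I$. We split $T$ into at most three factors, and use \eqref{eq.T2}
inside $I$ and \eqref{eq.T1} outside. Expanding the product gives
\eqref{eq.adm1}.
\end{proof}

Write the vectors $v$ associated to $f_+$ and $f_-$ as
\begin{equation*}
  v_+(y)=p_+(y)\,(1,r_+(y))^T,\qquad v_-(y)=p_-(y)\,(r_-(y),1)^T,
\end{equation*}
and set $\Delta_y=1-r_+(y)r_-(y)$. Computing the Wronskian we find
\begin{equation}\label{eq.a}
  a=p_+(y)p_-(y)\Delta_y .
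\end{equation}
For $\xi>0$, $\eta\ge0$, the Weyl functions
$w_\pm=\pm\partial_xf_\pm/f_\pm$, taken at $(0,y)$, have positive
imaginary part, and
\begin{equation}\label{eq.weyl}
  p_\pm=f_\pm\frac{ik+w_\pm}{2ik},\qquad
  1+r_\pm=\frac{2ik}{ik+w_\pm},\qquad
  \Delta_y=\frac{2ik(w_++w_-)}{(ik+w_+)(ik+w_-)} .
\end{equation}
Since $|ik+w_\pm|\ge\xi$, on $\Sigma_K$ we have $p_\pm\ne0$ and
$|r_\pm|\le4$.

\begin{lem}\label{lem.pr}
Let $\omega$ be admissible and $k\in\Sigma_K$. Then
\begin{gather}
  \Bigl|\log\Bigl|\frac{p_\pm(y')}{p_\pm(y)}\Bigr|\pm\eta(y'-y)\Bigr|
  \le C\mu_K[y,y']\qquad\text{if }|y-y'|\ge1/K,\label{eq.p}\\
  |r_\pm(y)|\le C\int e^{-2\eta|s-y|}d\mu_K(s).\label{eq.r}
\end{gather}
\end{lem}

\begin{proof}
We treat the sign $+$; the other case is symmetric. Suppose first that
$\ell=y'-y$ satisfies $1/K\le|\ell|\le2/K$, so that $\eta|\ell|\le12$,
and let $\mu=\mu_K[y,y']$. By \eqref{eq.adm1} and $|r_+|\le4$,
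\begin{equation}\label{eq.step}
  \frac{p_+(y)}{p_+(y')}\,\bigl(1,r_+(y)\bigr)
  =\bigl(e^{-ik\ell},e^{ik\ell}r_+(y')\bigr)+O(e^\mu-1).
\end{equation}
The first component gives $|p_+(y)/p_+(y')|\le e^{\eta\ell+C\mu}$.
Exchanging $y$ and $y'$ we obtain \eqref{eq.p} for such $\ell$. The
general case follows by subdivision, since each point lies in at most two
of the closed subintervals.

For $\ell=1/K$ and $\mu\le1$, the second component of \eqref{eq.step}
now gives
\begin{equation*}
  |r_+(y)|\le e^{-2\eta/K}|r_+(y+1/K)|+C\mu_K[y,y+1/K].
\end{equation*}
For $\mu\ge1$ this is trivial. We iterate, recall that $r_+(y')\to0$ as
$y'\to+\infty$, and obtain \eqref{eq.r}.
\end{proof}

We close the section with two consequences of \eqref{eq.argg} and
\eqref{eq.weyl}. Let $F$ be either $\log g$ or $\log\Delta_y$. Then $F$
is holomorphic in the first quadrant, continuous up to the positive real
axis, and $|\im F|\le C$. For $R\ge1$ and $0<h\le s/(4R)$ it follows that
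\begin{gather}
  |F(k)-F(s+ih)|\le C_R\bigl(1+\log^+(h/\eta)\bigr),\qquad
  k\in B^+(s,Rh),\label{eq.bloch}\\
  \int_s^{s+h}|F(s')-F(s'+ih)|\,ds'\le Ch.\label{eq.bmo}
\end{gather}
Indeed, \eqref{eq.bloch} comes from the gradient bound
$|F'(k)|\le C/\eta$ for $\eta\le\xi$. Next, the real and imaginary parts
of $F-F(s+ih)$ have the same $L^2$ norm with respect to the harmonic
measure of the quadrant at $s+ih$. This measure has density at least
$1/(Ch)$ on $[s,s+h]$. Together with \eqref{eq.bloch}, this proves
\eqref{eq.bmo}.

\section{The high energy analysis}\label{sec.high}

In this section we fix $(t,x)=(1/12,0)$; the general case will follow by
scaling. The symbols $f_\pm$, $m_\pm$, $g$, $\zeta$ refer to this point.
Our aim is the following estimate.

\begin{prop}\label{prop.high}
There are absolute constants $c_0,C>0$ with the following property. If
$\omega$ is admissible and $K_0$ is a power of $2$ such that
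$1+\omega(K_0)\le c_0K_0^{3/2}$, then
\begin{equation}\label{eq.high}
  \sup_{\Lambda\ge36K_0^2}
  \Bigl|\int_\Lambda^\infty\zeta(\lambda)\,d\lambda\Bigr|
  \le C\,\Omega,\qquad
  \Omega=\sum_{K=2^j\ge K_0}K^{1/2}\omega(K).
\end{equation}
\end{prop}

Let $A_y(k)$ be the value at $(1/12,0)$ of the solution of
\eqref{eq.lax} with $\psi=1$, $\psi_x=ik$ at $(0,y)$. This is an entire
function, equal to $e^{i(k^3/3-ky)}$ when $u_0=0$. We set
\begin{equation*}
  A_y^*(k)=A_y(-k)=\overline{A_y(\bar k)},\qquad
  U_y=\log\bigl(|A_y|^2+|A_y^*|^2\bigr).
\end{equation*}
The function $U_y$ is subharmonic in the whole plane, and
$U_y(\bar k)=U_y(k)$. Every solution of \eqref{eq.lax} satisfies
$\psi(1/12,0)=(A_y,A_y^*)\,v(y)$. Hence
\begin{equation}\label{eq.AT}
  (A_y,A_y^*)=(A_{y'},A_{y'}^*)\,T(y',y),
\end{equation}
and, omitting $y$ from the notation,
\begin{equation}\label{eq.fA}
  f_+=p_+(A+r_+A^*),\qquad f_-=p_-(A^*+r_-A).
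\end{equation}
Define
\begin{equation*}
  Z_y=\frac{f_+\,p_-(y)}{f_-\,p_+(y)},\qquad D_y=\log|Z_y|.
\end{equation*}
The function $D_y$ is harmonic in the first quadrant and continuous up to
the positive real axis. From \eqref{eq.a} and \eqref{eq.fA} we get
\begin{equation}\label{eq.gA}
  g=\frac{(A+r_+A^*)(A^*+r_-A)}\Delta,\qquad
  AA^*=g\,\frac{(1-r_+/Z)(1-r_-Z)}\Delta .
\end{equation}
So, where $r_\pm$ are small and $D_y$ is bounded, $g$ is close to the
entire function $A_yA_y^*$, which is nonnegative on the real axis. This
is the cancellation that we need in \eqref{eq.trace}. The main task is to
find, for most $y$, a region where $D_y$ is bounded.

We first collect some estimates valid on $\Sigma_K$. Letting
$y'\to\pm\infty$ in \eqref{eq.p} and using \eqref{eq.adm2}, we obtain
\begin{equation}\label{eq.rough}
  \bigl|D_y+2\im(k^3/3-ky)\bigr|\le1+C\omega(K).
\end{equation}
For $|y-y'|\ge1/K$, \eqref{eq.p} also gives
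\begin{equation}\label{eq.DD}
  |D_{y'}-D_y-2\eta(y'-y)|\le C\mu_K[y,y'].
\end{equation}
Since $|f_\pm/p_\pm(y)|^2=|g\Delta_y|e^{\pm D_y}$ and $|r_\pm|\le4$,
formula \eqref{eq.fA} implies
\begin{equation}\label{eq.Ulow}
  U_y\ge|D_y|+\log|g\Delta_y|-C .
\end{equation}
On the other hand, solving \eqref{eq.fA} at the point $y'$ we find
\begin{equation*}
  |A_{y'}|+|A_{y'}^*|\le
  C\bigl(|f_+p_-(y')|+|f_-p_+(y')|\bigr)/|a| .
\end{equation*}
As $|f_\pm p_\mp(y)/a|^2=|g/\Delta_y|e^{\pm D_y}$, \eqref{eq.p} yields
\begin{equation}\label{eq.Uup}
  U_{y'}\le|D_y+2\eta(y'-y)|+\log|g/\Delta_y|+C+C\mu_K[y,y']
\end{equation}
for $|y-y'|\ge1/K$. The same holds for $y'=y$ without the last term.

Estimate \eqref{eq.rough} is too weak when $\omega(K)$ is large. We
improve it by means of the following lemma on harmonic functions, in
which integrals over half discs are taken with respect to area.

\begin{lem}\label{lem.harm}
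Let $C_*\ge1$, let $\eps>0$ be small enough depending on $C_*$, and let
$n\ge\eps^{-3}$. Let $D$ be real and harmonic in $B^+(0,n/2)$ and
continuous on its closure. Assume that
\begin{equation}\label{eq.H1}
  \Bigl|D(z)+2\im\Bigl(z^2+\frac{z^3}{3n}\Bigr)\Bigr|\le\eps^2n,
\end{equation}
and that for all real $s,\sigma$ with $|s|\le n/16$
\begin{equation}\label{eq.H2}
  |D(s)|\le\frac2\pi\int_{B^+(s,1)}|D(z)-\sigma\im z|
  +C_*\eps|\sigma|+e(s),
\end{equation}
where $e\ge0$ has integral at most $C_*$ on every interval of length one.
Then there is a real $s_0$, with $|s_0|\le\eps^2n$, such that
\begin{align}
  |s-s_0|&\le|D(s+i)|+C &&\text{for }|s|\le n/16,\label{eq.C1}\\
  \int_{B^+(s_0,R)}|D|&\le C_R &&\text{for }1\le R\le n/16.\label{eq.C2}
\end{align}
The constants may depend on $C_*$, but not on $\eps$ or $n$.
\end{lem}

\begin{proof}
By \eqref{eq.H1}, $D(s+i)$ has opposite signs at $s=\pm\eps^2n$. We choose
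$s_0$ between these points with $D(s_0+i)=0$.

Let $d=D\,\mathbf 1_{[-n/4,n/4]}$ on the real line, so that
$|d|\le\eps^2n$. The function
\begin{equation*}
  D+2\im\bigl(z^2+z^3/(3n)\bigr)-P[d]
\end{equation*}
is bounded by $2\eps^2n$ and vanishes on $(-n/4,n/4)$. By reflection and
Cauchy's estimates we can therefore write
\begin{equation}\label{eq.Phi}
  D=\im\Phi+P[d],\qquad |\Phi''+4|\le1\ \text{ on }B(0,n/8),
\end{equation}
where $\Phi$ is holomorphic and real on the real axis. If
$B(s,R)\subset B(0,n/8)$ and $R\ge1$, Taylor's formula and the explicit
form of the Poisson kernel give
\begin{gather}
  |\im\Phi(z)-(\im z)\im\Phi(s+i)|\le C_R,\qquad z\in B^+(s,R),
  \label{eq.tay}\\
  \int_{B^+(s,R)}|P_z(s')-(\im z)P_{s+i}(s')|\le C_R(1+|s'-s|)^{-3},
  \qquad s'\in\R.\label{eq.ker}
\end{gather}

Set $q(s)=1+\eps|s-s_0|$, and let $\beta$ be the least number $\ge1$ such
that
\begin{equation}\label{eq.beta}
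  |d|\le\beta q+e\quad\text{on }\R .
\end{equation}
It is finite because $d$ is bounded. We claim that $\beta\le C$. For
$|s|\ge n/16$ we have $|d(s)|\le\eps^2n\le q(s)$, so we fix $s$ with
$|s|\le n/16$.

We begin with an estimate at height one. We have $P[e]\le C$ on the line
$\im z=1$. Moreover, splitting the integral at $|s'-s_0|=2|s-s_0|+2$,
\begin{equation*}
  \int|P_{s+i}(s')-P_{s_0+i}(s')|\,|s'-s_0|\,ds'\le C(1+|s-s_0|).
\end{equation*}
Thus \eqref{eq.beta} gives $|P[d](s+i)-P[d](s_0+i)|\le C\beta q(s)$.
Combining this with \eqref{eq.Phi} and $D(s_0+i)=0$, we get
\begin{equation}\label{eq.line}
  |D(s+i)+4(s-s_0)|\le|s-s_0|+C\beta q(s).
\end{equation}

Now let $Q=\beta q(s)$ and split $d=d_1+d_2$, where
$d_1=\max\{-Q,\min\{d,Q\}\}$. By \eqref{eq.beta},
\begin{equation*}
  |d_2(s')|\le e(s')+\beta\eps|s'-s| .
\end{equation*}
Put $\sigma_2=D(s+i)-P[d_1](s+i)$. Since $D-P[d_1]=\im\Phi+P[d_2]$,
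estimates \eqref{eq.tay} and \eqref{eq.ker} imply
\begin{equation}\label{eq.d2}
  \int_{B^+(s,1)}\bigl|D-P[d_1]-\sigma_2\im z\bigr|\le C(1+\beta\eps).
\end{equation}

For $d_1$ we gain a fixed factor. Suppose that $P[d_1](s+i)\ge0$. For
$z\in B^+(s,1)$ we have $P_z\ge\frac12(\im z)P_{s+i}$. Applying this to
$Q+d_1\ge0$ we find
\begin{equation*}
  -Q+\tfrac12Q\im z\le P[d_1](z)\le Q .
\end{equation*}
Hence, with $\sigma_1=Q/4$,
\begin{equation}\label{eq.d1}
  \bigl|P[d_1](z)-\sigma_1\im z\bigr|\le Q\bigl(1-\tfrac14\im z\bigr).
\end{equation}
If $P[d_1](s+i)<0$, the same holds with $\sigma_1=-Q/4$. The mean of
$\im z$ over $B^+(s,1)$ is $4/(3\pi)$, so the mean of the right side of
\eqref{eq.d1} is less than $\frac9{10}Q$.

We apply \eqref{eq.H2} with $\sigma=\sigma_1+\sigma_2$. By
\eqref{eq.line}, $\eps|\sigma|\le C(1+\beta\eps)q(s)$. Using
\eqref{eq.d2} and \eqref{eq.d1} we arrive at
\begin{equation*}
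  |d(s)|\le\Bigl(\tfrac9{10}\beta+C\eps\beta+C\Bigr)q(s)+e(s).
\end{equation*}
By minimality, $\beta\le(\frac9{10}+C\eps)\beta+C$, which proves the
claim for small $\eps$.

Now \eqref{eq.C1} follows from \eqref{eq.line}. To obtain \eqref{eq.C2},
write $D(z)=D(z)-(\im z)D(s_0+i)$ and use \eqref{eq.tay},
\eqref{eq.ker} at $s=s_0$ together with \eqref{eq.beta}.
\end{proof}

We return to the Jost functions. Let $\eps>0$ be a small absolute
constant, to be fixed below, and take $c_0=\eps^3$ in Proposition
\ref{prop.high}. Until $\eps$ is fixed, all constants are independent of
it. For integers $n\ge(2K_0)^{3/2}$ set
\begin{equation*}
  y_n=n^{4/3},\qquad h_n=n^{-1/3}.
\end{equation*}
We say that $n$ belongs to the \emph{block} $K$ if $K$ is the power of
$2$ with $2K\le\sqrt{y_n}<4K$. Within a block, $h_n\simeq K^{-1/2}$ and
$y_{n+1}-y_n\simeq K^{1/2}$. The change of variable
\begin{equation}\label{eq.z}
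  k=\sqrt{y_n}+h_nz
\end{equation}
maps $B^+(0,n/2)$ into $\Sigma_K$, and it turns $k^3/3-ky_n$ into
$z^2+z^3/(3n)$ plus a real constant.

We call an index $n$ in the block $K$ \emph{good} if
\begin{equation}\label{eq.good}
  \mu_K[y_n-\ell/h_n,\,y_n+\ell/h_n]\le\eps\ell
  \qquad\text{for all }\ell\ge1,
\end{equation}
and \emph{bad} otherwise. For good $n$, \eqref{eq.r} and \eqref{eq.good}
give
\begin{equation}\label{eq.rgood}
  |r_\pm(y_n)|\le C\eps\Bigl(1+\frac{h_n}\eta\Bigr)\ \text{ on }\Sigma_K,
  \qquad
  \gamma_n:=\int e^{-h_n|s-y_n|}d\mu_K(s)\le C\eps .
\end{equation}
In particular $|\Delta_{y_n}-1|\le1/2$ at height $\eta=h_n$.

\begin{lem}\label{lem.center}
To each good $n$ we can associate a real number $\xi_n$, with
$|\xi_n-\sqrt{y_n}|\le\eps^2\sqrt{y_n}$, such that
\begin{equation}\label{eq.Dloc}
  h_n^{-2}\int_{B^+(\xi_n,Rh_n)}|D_{y_n}|\le C_R,\qquad1\le R\le n/16 .
\end{equation}
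If $n<n'$ are both good, then
\begin{equation}\label{eq.lip}
  |\xi_{n'}^2-\xi_n^2|\le C(y_{n'}-y_n).
\end{equation}
\end{lem}

\begin{proof}
Write $y=y_n$, $h=h_n$. We check that $D_y$, as a function of the variable
$z$ in \eqref{eq.z}, satisfies the assumptions of Lemma \ref{lem.harm}
with an absolute constant $C_*$. Since
$1+\omega(K)\le\eps^3K_0^{3/2}\le\eps^3n$, we have $n\ge\eps^{-3}$, and
\eqref{eq.H1} follows from \eqref{eq.rough}.

Given $\sigma\in\R$, let $\ell$ be an integer nearest to $-\sigma/2$ and
let $y'=y+\ell/h$. Let $k$ be real with $|k-\sqrt y|\le\sqrt y/16$. By
\eqref{eq.AT}, \eqref{eq.adm1} and \eqref{eq.good},
\begin{equation*}
  U_y(k)\le U_{y'}(k)+2\eps|\ell| .
\end{equation*}
Since $U_{y'}$ is subharmonic and symmetric, $U_{y'}(k)$ is at most its
mean over $B^+(k,h)$. We bound this mean by \eqref{eq.Uup}, and we bound
$U_y(k)$ from below by \eqref{eq.Ulow}. Noting that
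$2\eta(y'-y)=2\ell\im z$, and using \eqref{eq.bloch} and
$|\Delta_y(k+ih)|\simeq1$, we obtain \eqref{eq.H2} with
\begin{equation*}
  e=C+\Bigl|\log\Bigl|\frac{g(k)}{g(k+ih)}\Bigr|\Bigr|
     +\Bigl|\log\Bigl|\frac{\Delta_y(k)}{\Delta_y(k+ih)}\Bigr|\Bigr| .
\end{equation*}
We extend $e$ by zero. By \eqref{eq.bmo} it has bounded integrals over
unit intervals of the variable $z$. Thus Lemma \ref{lem.harm} applies, and
$\xi_n=\sqrt y+hs_0$ satisfies \eqref{eq.Dloc}.

If $n'>1.01\,n$, then \eqref{eq.lip} is obvious, since both $\xi_n^2$ and
$\xi_{n'}^2$ are at most $2y_{n'}$. Otherwise consider the point
$k=\xi_{n'}+ih_n$. In the variable \eqref{eq.z} it is of the form $s+i$
with $|s|\le n/16$. By \eqref{eq.Dloc} for $n'$ and the mean value
property, $|D_{y_{n'}}(k)|\le C$. Since $h_n(y_{n'}-y_n)\le2(n'-n)$,
\eqref{eq.DD} and \eqref{eq.good} give $|D_{y_n}(k)|\le C(n'-n)$. Now
\eqref{eq.C1} yields $|\xi_{n'}-\xi_n|\le Ch_n(n'-n)$, which implies
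\eqref{eq.lip}.
\end{proof}

Set $k_n=\xi_n+ih_n$. By \eqref{eq.lip} we can fix an absolute constant
$R\ge2$ such that $\xi_{n+1}$ and $k_{n+1}$ lie in $B(\xi_n,Rh_n)$
whenever $n$ and $n+1$ are both good.

\begin{lem}\label{lem.log}
Let $\eps$ be small enough, let $n$ be a good index in the block $K$, and
let $A=A_{y_n}$. Then on $B(\xi_n,Rh_n)$
\begin{equation}\label{eq.AA}
  |A|^2\simeq|A^*|^2\simeq|g(k_n)|,\qquad|\arg(AA^*)|\le7\pi/8 .
\end{equation}
The principal logarithm $\Gamma_n=\log(AA^*)$ is real on the diameter,
and on $B^+(\xi_n,Rh_n)$ it satisfies
\begin{align}
  |\log g-\Gamma_n|&\le C\min\{1,\omega(K)\}
     \bigl(1+\log^+(h_n/\eta)\bigr),\label{eq.G1}\\
  |\log g-\Gamma_n|&\le C\gamma_n\qquad\text{if }\eta\ge h_n/2.
     \label{eq.G2}
\end{align}
\end{lem}

\begin{proof}
We apply the submean inequality for $U_{y_n}$ on discs of radius $h_n$.
By \eqref{eq.Uup} with $y'=y=y_n$, \eqref{eq.Dloc} and \eqref{eq.bloch},
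we get
\begin{equation}\label{eq.Aup}
  |A|^2+|A^*|^2\le C|g(k_n)|\quad\text{on }B(\xi_n,2Rh_n).
\end{equation}
Thus the functions $F(z)=(AA^*)(\xi_n+h_nz)/|g(k_n)|$ are uniformly
bounded on $B(0,2R)$. We claim that, for small $\eps$, on $B(0,R)$ they
are bounded away from zero and satisfy $|\arg F|\le7\pi/8$.

If not, there is a sequence of such functions, corresponding to varying
data and to $\eps\to0$, along which either $\inf_{B(0,R)}|F|\to0$ or the
bound on the argument fails. A subsequence converges locally uniformly in
$B(0,2R)$ to a holomorphic function $F_\infty$. On compact subsets of the
open upper half disc, $D_{y_n}$ stays bounded by \eqref{eq.Dloc}, and
$r_\pm\to0$ by \eqref{eq.rgood}. So $AA^*/g\to1$ there, by
\eqref{eq.gA}. Hence $|F_\infty(i)|=1$ and, by \eqref{eq.argg},
$F_\infty$ maps the upper half disc into the closed sector
$\{|\arg w|\le3\pi/4\}\cup\{0\}$. Since
$F_\infty(\bar z)=\overline{F_\infty(z)}$, it maps the whole disc into
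this sector. By the open mapping theorem $F_\infty$ has no zeros. This
contradicts the choice of the sequence and proves the claim. Together
with \eqref{eq.Aup}, it gives \eqref{eq.AA}.

On the real axis $AA^*=|A|^2$, so $\Gamma_n$ is real there. The first
identity in \eqref{eq.gA} and $|A|\simeq|A^*|$ show that
\begin{equation*}
  |\log g-\Gamma_n|\le C(|r_+|+|r_-|)
\end{equation*}
whenever the right side is small. No multiple of $2\pi i$ can occur,
because of the bounds on the two arguments. By \eqref{eq.r} and
\eqref{eq.rgood} this proves \eqref{eq.G2}, and it proves \eqref{eq.G1}
when $\omega(K)$ is below a small absolute constant. In the other case
\eqref{eq.G1} follows from \eqref{eq.AA} and \eqref{eq.bloch}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.high}]
We may assume $\Omega<\infty$. For a good $n$ in the block $K$ define
\begin{equation*}
  J_n=\im\int_{[\xi_n,k_n]}(\log g-\Gamma_n)\,2k\,dk .
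\end{equation*}
By \eqref{eq.G1},
\begin{equation}\label{eq.J}
  |J_n|\le CK^{1/2}\min\{1,\omega(K)\}.
\end{equation}
Let $n<n'$ be consecutive good indices. We estimate
\begin{equation*}
  E_n=\int_{\xi_n^2}^{\xi_{n'}^2}\zeta\,d\lambda-J_n+J_{n'} .
\end{equation*}
The integral is oriented; we do not need the $\xi_n$ to be increasing.

Suppose first that $n'=n+1$. Since $\Gamma_n$ is real on the real axis,
the integral of $\zeta$ is the imaginary part of the integral of
$(\log g-\Gamma_n)2k$ from $\xi_n$ to $\xi_{n+1}$. By Cauchy's theorem,
\begin{equation*}
  E_n=\im\int_{[k_n,k_{n+1}]}(\log g-\Gamma_n)\,2k\,dk
  +\im\int_{[\xi_{n+1},k_{n+1}]}(\Gamma_n-\Gamma_{n+1})\,2k\,dk .
\end{equation*}
On the first segment we use \eqref{eq.G2}. On the second one
$\eta(y_{n+1}-y_n)\le2$, so by \eqref{eq.adm1} the matrix
$T(y_n,y_{n+1})$ differs by $O(\gamma_n)$ from a bounded diagonal matrix
of determinant one. Such a diagonal matrix preserves the product $AA^*$.
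Hence \eqref{eq.AT} and \eqref{eq.AA} give
$|\Gamma_n-\Gamma_{n+1}|\le C\gamma_n$, provided $\eps$ is small. We now
fix $\eps$. We have proved that
\begin{equation}\label{eq.E1}
  |E_n|\le CK^{1/2}\gamma_n\qquad\text{if }n'=n+1 .
\end{equation}
If instead $n'\ge n+2$, we use $|\zeta|\le\pi/2$, \eqref{eq.lip} and
\eqref{eq.J} to get
\begin{equation}\label{eq.E2}
  |E_n|\le C(y_{n'}-y_n)\le C\sum_{n<j<n'}j^{1/3},
\end{equation}
where all the indices $j$ in the sum are bad.

Next we sum over a block $K$. Its points $y_n$ have spacing
$\simeq K^{1/2}\simeq1/h_n$, so $\sum\gamma_n\le C\omega(K)$. For each bad
$j$ there is an interval $I$ centered at $y_j$ with
\begin{equation*}
  |I|\ge K^{1/2}/C,\qquad K^{-1/2}|I|\le C\mu_K(I).
\end{equation*}
Choose a disjoint subfamily of these intervals whose triples cover all of
them. Each triple contains at most $CK^{-1/2}|I|$ points of the block.
Hence the block contains at most $C\omega(K)$ bad indices, and for each of
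them $j^{1/3}\simeq K^{1/2}$. By \eqref{eq.E1} and \eqref{eq.E2},
\begin{equation}\label{eq.sum}
  \sum_{n\text{ good}}|E_n|+\sum_{j\text{ bad}}j^{1/3}\le C\Omega .
\end{equation}
In particular there are only finitely many bad indices. Since
$\xi_n\to\infty$ and $J_n\to0$, the sum telescopes, and with \eqref{eq.J}
we obtain
\begin{equation}\label{eq.tail}
  \Bigl|\int_{\xi_n^2}^\infty\zeta\,d\lambda\Bigr|\le C\Omega
  \qquad\text{for every good }n .
\end{equation}

Finally let $\Lambda\ge36K_0^2$, and let $n_1$ be the first good index.
If $\Lambda<\xi_{n_1}^2$, then the whole block $K_0$ is bad. In this case
$\xi_{n_1}^2\le C\Omega$ by \eqref{eq.sum}, and \eqref{eq.high} follows
from \eqref{eq.tail} and $|\zeta|\le\pi/2$. Otherwise there are
consecutive good indices $n<n'$ with $\xi_n^2\le\Lambda\le\xi_{n'}^2$.
The integral of $|\zeta|$ over $[\xi_n^2,\xi_{n'}^2]$ is at most
$C\Omega$. This follows from \eqref{eq.lip} and \eqref{eq.zeta2} if
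$n'=n+1$, and from \eqref{eq.lip} and \eqref{eq.sum} if $n'\ge n+2$. By
\eqref{eq.tail} the proof is complete.
\end{proof}

\section{The low energy analysis}\label{sec.low}

For large data the bound $|\zeta|\le\pi/2$ will be enough at low energy.
For small data we need an estimate which is linear in $M$.

\begin{lem}\label{lem.low}
Let $(t,x)=(1/12,0)$ and $\Lambda\ge1$. There are $M_0\in(0,1)$ and
$C_\Lambda$, depending only on $\Lambda$, such that
\begin{equation*}
  \Bigl|\int_0^\Lambda\zeta\,d\lambda\Bigr|\le C_\Lambda M
  \qquad\text{if }M\le M_0 .
\end{equation*}
\end{lem}

\begin{proof}
In this proof the constants depend on $\Lambda$. Take $y=0$, and let $k$
lie in the closed first quadrant with $|k|^2=\Lambda$. Letting
$y'\to\pm\infty$ in \eqref{eq.T1} we get $p_\pm=1+O(M)$ and $r_\pm=O(M)$.
By \eqref{eq.LT}, $|\BB_\pm|=1+O(M)$. Thus $|D_0|\le C$ by Lemma
\ref{lem.quot}, and \eqref{eq.gA} gives
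\begin{equation*}
  A_0A_0^*=g\,(1+O(M)).
\end{equation*}
The left side is even in $k$, so it is an entire function $F(\lambda)$,
real for real $\lambda$. On the upper half of the circle
$|\lambda|=\Lambda$ it has a continuous logarithm $\Gamma=\log g+O(M)$.

At $\lambda=\Lambda$ we have $F=|A_0|^2>0$ and
$|\im\Gamma|\le\pi/2+O(M)$. At $\lambda=-\Lambda$, $F$ is real and
$\im\Gamma=O(M)$. So $\Gamma$ is real at both points, and by reflection it
extends to a continuous logarithm of $F$ on the whole circle. By the
argument principle $F$ has no zeros in the disc. Hence $\Gamma$ extends
holomorphically to the disc and is real on the diameter.

The singularities of $\log g$ on the diameter are at most logarithmic. We
can therefore move the path of integration to the semicircle, and we find
\begin{equation*}
  \int_{-\Lambda}^\Lambda\zeta\,d\lambda
  =\im\int_{-\Lambda}^\Lambda(\log g-\Gamma)\,d\lambda=O(M).
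\end{equation*}
It remains to note that
$0\le\int_{-\Lambda}^0\zeta\,d\lambda\le\pi\kappa_1^2\le M^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.1}]
Assume first that $u_0$ is a Schwartz function. Since $u(-t,-x)$ is also a
solution, we may take $t>0$. Fix $(t,x)$ and set
\begin{equation*}
  \rho=(12t)^{1/3},\qquad
  \widetilde u(s,y)=\rho^2u(\rho^3s,x+\rho y).
\end{equation*}
This is a solution whose datum has $L^1$ norm $\widetilde M=\rho M$. Its
function $\zeta$ at the point $(1/12,0)$ is
$\widetilde\zeta(\lambda)=\zeta(\lambda/\rho^2)$. If $\omega(K)$ is
admissible for $u_0$, then $\omega(K/\rho)$ is admissible for
$\widetilde u(0)$.

We apply Proposition \ref{prop.high} to $\widetilde u$ with the admissible
function $C\widetilde M/K$. We can choose
$K_0\simeq(1+\widetilde M)^{2/5}$, and then
$\Omega\le C\widetilde MK_0^{-1/2}$. Using $|\widetilde\zeta|\le\pi/2$ on
$[0,36K_0^2]$ and scaling back, we obtain
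\begin{equation}\label{eq.delta}
  \sup_{\Lambda\ge0}\Bigl|\int_\Lambda^\infty\zeta\,d\lambda\Bigr|
  \le\delta(t):=C\rho^{-2}(1+\rho M)^{4/5}.
\end{equation}
For $\widetilde M\le1$ we can take $K_0$ to be an absolute constant. Let
$M_0$ be given by Lemma \ref{lem.low} for $\Lambda=36K_0^2$. If
$\widetilde M\le M_0$, that lemma and Proposition \ref{prop.high} give
$|\int_0^\infty\widetilde\zeta\,d\lambda|\le C\widetilde M$. If
$\widetilde M\ge M_0$ we use \eqref{eq.delta}. In both cases
\eqref{eq.trace} yields
\begin{equation*}
  |u(t,x)-u_d(t,x)|\le C\rho^{-2}\min\{\rho M,(\rho M)^{4/5}\},
\end{equation*}
which is \eqref{eq.main}.

For $\rho\le1$, \eqref{eq.main2} follows from \eqref{eq.main}. For
$\rho\ge1$ we use the admissible function $C_2\log(1+\rho/K)$. The
assumption of Proposition \ref{prop.high} holds for some
$K_0\le C_3\rho^{1/4}$, with $C_3$ depending only on $C_2$, and
\begin{equation*}
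  \Omega\le C_2\sum_{K=2^j}K^{1/2}\log(1+\rho/K)\le CC_2\,\rho^{1/2}.
\end{equation*}
Therefore
$|u-u_d|\le C\rho^{-2}(K_0^2+\Omega)\le C(\|u_0\|_{L^1_1})\rho^{-3/2}$,
which is \eqref{eq.main2}.

Now let $u_0\in L^1$. By truncation and mollification we find Schwartz
data $u_0^{(n)}\to u_0$ in $H^{-1}$ with
$\|u_0^{(n)}\|_{L^1}\le\|u_0\|_{L^1}$, and with
$\|u_0^{(n)}\|_{L^1_1}\le2\|u_0\|_{L^1_1}$ if the latter is finite. By
\cite{KV}, $u^{(n)}(t)\to u(t)$ in $H^{-1}$. A potential $V\in H^{-1}$ is
a relatively compact perturbation of $-d^2/dx^2$ in the sense of forms,
and
\begin{equation*}
  \Bigl|\int V|f|^2\Bigr|\le C\|V\|_{H^{-1}}\|f\|_{H^1}^2 .
\end{equation*}
So, by the min-max principle, $\kappa_j^{(n)}\to\kappa_j$ and
$\nu_j^{(n)}(t,x)\to\nu_j(t,x)$. By interlacing and \eqref{eq.LT}, the
terms with $j>J$ in \eqref{eq.ud} contribute at most
$\|u_0\|_{L^1}^2/J^2$, uniformly in $n$. Hence $u_d^{(n)}(t)\to u_d(t)$
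pointwise and boundedly, and \eqref{eq.main}, \eqref{eq.main2} pass to the
limit.
\end{proof}

\section{The discrete spectrum}\label{sec.disc}

We now prove Proposition \ref{prop.sol}. Let $\varphi_j(t,x)$ be a real
eigenfunction of $H(t)$ for the eigenvalue $-\kappa_j^2<0$, normalized in
$L^2$, and let $\delta(t)$ be as in \eqref{eq.delta}. Notice that
$\delta(t)$ decreases to zero as $t\to+\infty$.

\begin{lem}\label{lem.eig}
Let $u_0\in L^1$ be real. If $\kappa_J^2>\delta(t)$, then
\begin{equation}\label{eq.eig1}
  \Bigl\|u(t)+4\sum_{j=1}^J\kappa_j\varphi_j(t)^2\Bigr\|_{L^\infty}
  \le2\kappa_{J+1}^2+C\delta(t).
\end{equation}
Moreover, for each $j$ with $\kappa_j>0$ there is $C_j$, depending on
$u_0$, such that
\begin{equation}\label{eq.eig2}
  \varphi_j(t,x)^2\le C_je^{-2\kappa_j|x-4\kappa_j^2t|},\qquad t\ge1 .
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $u_0$ is a Schwartz function, with $N$ negative
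eigenvalues. Fix $(t,x)$ and write
\begin{equation*}
  \Pi(z)=\prod_{j=1}^N\frac{z-\nu_j^2}{z-\kappa_j^2}
  =1+\sum_{j=1}^N\frac{c_j}{z-\kappa_j^2}.
\end{equation*}
By \eqref{eq.exp}, \eqref{eq.delta} and an integration by parts, at
$k=i\tau$ with $\tau>0$ we have
\begin{equation*}
  2\tau G=g=\Pi(\tau^2)e^{\vartheta(\tau)},\qquad
  |\vartheta(\tau)|\le\delta(t)/\tau^2,
\end{equation*}
where $\vartheta$ is real. Comparing residues gives
\begin{equation}\label{eq.res}
  2\kappa_j\varphi_j^2=c_je^{\vartheta(\kappa_j)},
\end{equation}
so that $c_j\ge0$. The expansion of $\Pi$ at infinity gives
$u_d=-2\sum c_j$, and $\Pi(0)\ge0$ gives $\sum c_j/\kappa_j^2\le1$.
Consequently
\begin{equation*}
  \sum_{j>J}c_j\le\kappa_{J+1}^2,\qquad
  \sum_{j\le J}c_j|e^{\vartheta(\kappa_j)}-1|\le C\delta(t).
\end{equation*}
Since $|u-u_d|\le\delta(t)$, this proves \eqref{eq.eig1}.

At $k=i\kappa_j$ the two Jost functions are proportional solutions of
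\eqref{eq.lax}. Hence there is a constant $z_j$, independent of $t,x$,
such that
\begin{equation*}
  |m_-|=e^{-2\kappa_j(x-4\kappa_j^2t-z_j)}|m_+| .
\end{equation*}
Using Lemma \ref{lem.quot} and $|\BB_\pm|\le1$, we deduce
\begin{equation*}
  |(\BB_+\BB_-)(i\kappa_j)|\le
  2e^{CM/\kappa_j}e^{-2\kappa_j|x-4\kappa_j^2t-z_j|}.
\end{equation*}
On the other hand, since $\nu_l\le\kappa_l$,
\begin{equation*}
  c_j=\frac{\prod_l|\kappa_j^2-\nu_l^2|}
           {\prod_{l\ne j}|\kappa_j^2-\kappa_l^2|}
  \le4\kappa_j^2\,|(\BB_+\BB_-)(i\kappa_j)|
  \prod_{l\ne j}\frac{\kappa_j+\kappa_l}{|\kappa_j-\kappa_l|}.
\end{equation*}
By \eqref{eq.LT}, the last product is at most
$\exp(M/\min_{l\ne j}|\kappa_j-\kappa_l|)$. Thus \eqref{eq.res} gives
\begin{equation}\label{eq.eig3}
  \varphi_j(t,x)^2\le C_je^{-2\kappa_j|x-4\kappa_j^2t-z_j|},
  \qquad t\ge1,
\end{equation}
where $C_j$ is controlled by $M$ and by lower bounds for $\kappa_j$ and
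for its distance from the other $\kappa_l$.

For general $u_0$ we use the approximations of Section \ref{sec.low}. The
eigenvalue $-\kappa_j^2$ is simple and isolated. Hence
$\varphi_j^{(n)}(t)\to\varphi_j(t)$ in $H^1$, up to sign, and the
constants in \eqref{eq.eig3} stay bounded. The numbers $z_j^{(n)}$ also
stay bounded, for otherwise \eqref{eq.eig3} would give $\varphi_j(1)=0$.
Passing to the limit we obtain \eqref{eq.eig1} and \eqref{eq.eig2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.sol}]
Fix $j$ and set
\begin{equation*}
  \phi^t(y)=\varphi_j(t,4\kappa_j^2t+y),\qquad
  V^t(y)=u(t,4\kappa_j^2t+y).
\end{equation*}
Then $(\phi^t)''=(\kappa_j^2+V^t)\phi^t$, and $V^t$ is uniformly bounded
for $t\ge1$ by Theorem \ref{thm.1}. Together with \eqref{eq.eig2}, this
shows that the family $\{\phi^t\}_{t\ge1}$ is precompact in
$L^2\cap L^\infty$.

By \eqref{eq.eig2}, each of the other eigenfunctions tends to zero locally
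uniformly in this moving frame. Applying \eqref{eq.eig1} with $J$ maximal,
or arbitrarily large if there are infinitely many eigenvalues, we see that
\begin{equation*}
  V^t+4\kappa_j(\phi^t)^2\to0\quad\text{in }L^\infty_{\mathrm{loc}}
  \quad\text{as }t\to+\infty .
\end{equation*}
So every limit point $\phi$ of $\phi^t$ as $t\to+\infty$ satisfies
\begin{equation*}
  \phi''=\kappa_j^2\phi-4\kappa_j\phi^3,\qquad\|\phi\|_{L^2}=1,\qquad
  \phi(y)^2\le C_je^{-2\kappa_j|y|}.
\end{equation*}
Integrating the equation we find
$\phi(y)^2=\frac12\kappa_j\sech^2(\kappa_j(y-y_0))$, with $y_0$ in a fixed
bounded interval. Hence we can choose $x_j(t)=4\kappa_j^2t+O(1)$ so that
\begin{equation*}
  \bigl\|4\kappa_j\varphi_j(t)^2
  -2\kappa_j^2\sech^2\bigl(\kappa_j(\,\cdot-x_j(t))\bigr)\bigr\|_{L^\infty}
  \to0 .
\end{equation*}
Inserting this in \eqref{eq.eig1} gives \eqref{eq.sol}.
\end{proof}

\end{document}
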